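\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\x{\mathbf x}
\def\d{{\rm d}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Lagrangian self-expanders asymptotic to two planes]{Classification of Lagrangian self-expanders asymptotic to two planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an oriented Lagrangian self-expander in $\C^n$ asymptotic to a pair of planes is either that pair or a Joyce--Lee--Tsui expander, times a Euclidean factor when the planes are not transverse. Nothing is assumed about the Maslov class, exactness or smoothness. For transverse planes we also remove the assumption of self-similarity.
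\end{abstract}

\maketitle

\section{Introduction}

Lagrangian mean curvature flow can leave a transverse double point alone or open it into a neck. The model for the second behaviour is a self-expander: a Lagrangian $L$ with $H=\x^\bot$, so that $\sqrt{2t}L$ moves by mean curvature. Self-expanders also appear as blow-downs of translating solutions. There they arise as weak limits, which need not be smooth a priori and whose asymptotic planes share a line. One therefore wants a uniqueness theorem that assumes as little as possible.

Joyce, Lee and Tsui \cite{jlt} constructed explicit self-expanders asymptotic to pairs of transverse Lagrangian planes; we recall them in Section \ref{basic}. Lotay and Neves \cite{ln} proved that, among smooth zero-Maslov class self-expanders, these are unique if $n=2$ and locally unique if $n>2$. Imagi, Joyce and Oliveira dos Santos \cite{ijo} used Fukaya categories to prove uniqueness for $n\geq3$, again for smooth exact self-expanders and transverse planes. (For self-expanders, exact and zero-Maslov class are equivalent.) In classifying exact, almost calibrated translators, H.~Yuan \cite{hyuan} recently identified their weak blow-downs by Floer theory, under an additional hypothesis on $|H|$ when $n\geq4$.

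For special Lagrangians more is known. Following J.~Lee \cite{lee}, Li and Wang \cite{lw} characterized Lawlor necks among all stationary integral cycles with the same asymptotic planes. Their proof uses that the Lagrangian angle is constant, and relies on scaling to match a given solution with a model. Neither is available for self-expanders.

Let $P_1,P_2\subset\C^n$ be distinct Lagrangian planes through the origin, and let $P_1+P_2$ denote the sum of their area measures.

\begin{dfn}\label{def}
A \emph{Lagrangian self-expander} is a locally integral $n$-current $L$ in $\C^n$ with $\partial L=0$, whose tangent planes are almost everywhere Lagrangian, and whose varifold has generalized mean curvature $H=\x^\bot$ and no singular first variation. It is \emph{asymptotic to $P_1+P_2$} if the mass measure of $\sqrt{2t}L$ tends to $P_1+P_2$ as $t\to0$.
\end{dfn}

This includes every oriented, properly embedded smooth Lagrangian with $H=\x^\bot$, whatever its topology and Maslov class. Our first result is a complete classification.

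\begin{thma}
Let $L$ be a Lagrangian self-expander asymptotic to $P_1+P_2$, and set $K=P_1\cap P_2$. Then, as varifolds, either
\begin{itemize}
\item $L=P_1+P_2$, or
\item $L=K\times\Sigma$, where $\Sigma\subset(K\oplus JK)^\bot$ is a Joyce--Lee--Tsui expander.
\end{itemize}
\end{thma}

Thus, apart from the planes themselves, $L$ is automatically smooth, exact and of zero-Maslov class. Let $\phi_1,\dots,\phi_m\in(0,\pi)$ be the non-zero angles from $P_1$ to $P_2$. If $m\geq2$, the second alternative consists of exactly one self-expander when $\sum\phi_j<\pi$ or $\sum\phi_j>(m-1)\pi$, and is empty otherwise. If $m=1$ it consists of two.

We deduce Theorem A from a statement about flows which need not be self-similar. The terminology is recalled in Section \ref{basic}.

\begin{thmb}
Let $n\geq2$ and let $P_1,P_2$ be transverse. Let $(L_t)_{0\leq t<T}$ be a unit-regular, cyclic, integral Brakke flow with $L_t\to L_0=P_1+P_2$ as $t\to0$, whose regular part is Lagrangian and orientable.

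Then either $L_t=L_0$ for all $t$, or there are $t_*\in[0,T)$ and a Joyce--Lee--Tsui expander $\Sigma$ asymptotic to $L_0$ such that
$$L_t=L_0\ \text{ for }t\leq t_*\qquad\text{and}\qquad L_t=\sqrt{2(t-t_*)}\,\Sigma\ \text{ for }t>t_*.$$
\end{thmb}

In particular this applies to every flow of oriented, properly immersed Lagrangians that is smooth for $t>0$ and comes out of $P_1+P_2$. For exact zero-Maslov class flows, the fact that self-expanders govern the flow out of a pair of planes goes back to Neves; see \cite[Section 5]{neves}.

\begin{rmk}
The equation must hold weakly across the singular set: Nakahara \cite{nakahara} found non-smooth examples which solve it on their smooth part. Orientability is implied by the zero-Maslov condition of \cite{ln,ijo}, and we use it in Section \ref{angle}. We do not know whether non-orientable examples exist.
\end{rmk}

The proof has three steps and uses no Floer theory.

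First, the integral of $\sin^+(\theta-a)$, where $\theta$ is the Lagrangian angle, decreases along the flow. If the integrand vanishes on both planes then the integral starts from zero. This confines $\theta$ to an arc of length less than $\pi$, so the Maslov class vanishes.

Second, we show that the planes satisfy the angle condition of \cite{jlt}. Area-minimizing pairs are excluded using Nance's calibration \cite{nance}; this is the calibration energy argument of Miura and Rupp \cite{mr}, and compare \cite{lee}. The remaining unwanted pairs are excluded by another monotone quantity.

Third, on $\Sigma$ the argument of each coordinate $z_j$ is, modulo $\pi$, a function $\psi_j(\theta)$ of the Lagrangian angle. We show that
$$\sum_{j=1}^n\big(\cot\psi_j(\theta)+\cot(\phi_j-\psi_j(\theta))\big)\,\big(\im (e^{-i\psi_j(\theta)}z_j)\big)^2$$
is a subsolution of the heat equation along any Lagrangian mean curvature flow whose angle lies in the same range as that of $\Sigma$. It is non-negative and starts from zero, so it vanishes, and this identifies the flow. The algebraic input here is a trace inequality of Li and Wang \cite{lw}.

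\vskip0.1in
{\bf Organization:} Section \ref{basic} fixes notation and shows that the singular set is negligible.

Section \ref{decay} describes the flow far from the origin.

Section \ref{angle} determines the range of the Lagrangian angle.

Section \ref{sub} constructs the subsolution.

Section \ref{flows} proves Theorem B, and Section \ref{expanders} proves Theorem A.

\section{Basic theory and notation}\label{basic}

We write $z_j=x_j+iy_j$ for the coordinates on $\C^n$, $J$ for the complex structure, $\x$ for the position vector and $B_R$ for the ball of radius $R$ about $0$. Euclidean differentiation is $\overline\nabla$, and $\nabla$, $\Delta$ refer to the induced metric.

The angle $\theta\in\R/2\pi\Z$ of an oriented Lagrangian is defined by $\d z_1\wedge\dots\wedge\d z_n=e^{i\theta}{\rm vol}$. We have $H=J\nabla\theta$, and $(\partial_t-\Delta)\theta=0$ under mean curvature flow \cite{ty}, where $\partial_t$ follows the normal motion. If $\tau$ solves the heat equation along the flow and $G=G(\x,\tau)$, the chain rule gives
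\begin{equation}\label{chain}
(\partial_t-\Delta)G=-Q[G],\qquad Q[G]=\tr_{TL}\overline\nabla^2G+2\langle\overline\nabla G_\tau,\nabla\tau\rangle+G_{\tau\tau}|\nabla\tau|^2 .
\end{equation}

Any ordered pair of transverse Lagrangian planes is unitarily equivalent to $(\R^n,\Pi_\phi)$, where $\Pi_\phi=\diag(e^{i\phi_j})\R^n$ and $\phi_j\in(0,\pi)$. Exchanging the planes replaces $\phi_j$ by $\pi-\phi_j$. We set $\bar\phi=\sum_j\phi_j$.

\subsection*{The Joyce--Lee--Tsui expanders}
Given $a_1,\dots,a_n>0$, define functions of $u\in\R$ by
$$p=\frac{e^{u^2}\prod_k(1+a_ku^2)-1}{u^2},\qquad r_j=\sqrt{a_j^{-1}+u^2},\qquad \psi_j=\int_{-\infty}^u\frac{\d u}{r_j^2\sqrt p},$$
and $\gamma=\arg(u+ip^{-1/2})\in(0,\pi)$. By \cite[Theorems C and D]{jlt},
$$\Sigma=\big\{(\xi_1r_1e^{i\psi_1},\dots,\xi_nr_ne^{i\psi_n})\,:\,\xi\in S^{n-1},\ u\in\R\big\}$$
is a properly embedded Lagrangian self-expander with angle $s=\gamma+\sum_j\psi_j$. It is asymptotic to $\R^n+\Pi_\phi$, where $\phi_j=\psi_j(+\infty)$, and $a\mapsto\phi$ is a bijection onto $\{\phi_j>0,\ \bar\phi<\pi\}$. A \emph{Joyce--Lee--Tsui expander} is a unitary image of such a $\Sigma$.

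Differentiating $\sin^{-2}\gamma=e^{u^2}\prod_k(1+a_ku^2)$ and using $\cot\gamma=u\sqrt p$ gives $\d s/\d u=-p^{-1/2}$. Hence $H$ vanishes nowhere on $\Sigma$, and we may regard $r_j,\psi_j,\gamma$ as functions of $s\in(\bar\phi,\pi)$. They satisfy
\begin{equation}\label{ode}
\psi_j'=-r_j^{-2},\qquad (r_j^2)'=-2\cot\gamma,\qquad \gamma+\sum_j\psi_j=s,
\end{equation}
and $\psi_j$ decreases from $\phi_j$ to $0$. The symmetry $u\mapsto-u$ becomes
\begin{equation}\label{sym}
\psi_j(s^*)=\phi_j-\psi_j(s),\qquad\text{where } s^*=\bar\phi+\pi-s.
\end{equation}

\subsection*{Brakke flows}
Let $(L_t)$ be an integral Brakke flow \cite{brakke}. Set
$$\Phi(x_0,l)=(4\pi l)^{-n/2}e^{-|\x-x_0|^2/4l},\qquad\Theta(x_0,t)=\lim_{l\to0}\int_{L_{t-l}}\Phi(x_0,l).$$
The Gaussian density $\Theta$ is at least $1$ on the space-time support in $\{t>0\}$. A point of this support is \emph{regular} if nearby the flow is smooth and embedded with multiplicity one. We write $\mathcal R$ for the set of regular points and $\mathcal S$ for the rest of the support in $\{t>0\}$.

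The flow is \emph{unit-regular} if all points of density one are regular. It is \emph{cyclic} if, for almost every $t$, the mod $2$ chain of $L_t$ has no boundary. Both properties pass to limits \cite{sw,white09}.

\begin{lem}\label{mono}
Let $(L_t)$ be an integral Brakke flow with $L_t\to L_0=P_1+P_2$, where the planes need not be transverse. Then $|H|^2$ is locally integrable in space-time, and $L_t$ has mass at most $Cr^n$ in every ball of radius $r$. If $f\geq0$ is a convex polynomial of degree at most two, then for $t,l>0$
\begin{equation}\label{meanvalue}
\int_{L_t}f\Phi(x_0,l)\leq\int_{L_0}f\Phi(x_0,l+t),\qquad f(x_0)\Theta(x_0,t)\leq\int_{L_0}f\Phi(x_0,t).
\end{equation}
\end{lem}

\begin{proof}
Brakke's inequality with the test function $(1-(|\x|^2+2nt)/R^2)_+^4$ bounds the mass of $L_t$ in $B_R$ by $C(R+\sqrt t)^n$. Testing with the square of a cut-off function bounds $\iint|H|^2$ locally. So Huisken's monotonicity formula applies with the weight $f$ \cite{huisken,ilmanen,ecker}. The weight contributes $-\int\Phi\tr_{TL}\overline\nabla^2f\leq0$, which gives \eqref{meanvalue}. With $d_k$ the distance to $P_k$ we have
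\begin{equation}\label{two}
\int_{L_0}\Phi(x_0,l)=e^{-d_1(x_0)^2/4l}+e^{-d_2(x_0)^2/4l}\leq2,
\end{equation}
and the mass bound follows by taking $f=1$ and $l=r^2$.
\end{proof}

From now until the end of Section \ref{flows}, $(L_t)$ is as in Theorem B. Let $t_*$ be the supremum of the times $t$ such that $L_s=L_0$ for all $s<t$. If $t_*=T$ there is nothing to prove.

If $0<t_*<T$, the points of $(P_1\cup P_2)\setminus\{0\}$ have density one at time $t_*$ and so are regular. Together with Brakke's inequality, this shows that $L_{t_*}=L_0$ and $L_t\to L_0$ as $t\downarrow t_*$. After translating time we may therefore assume that
\begin{equation}\label{nonstatic}
t_*=0 .
\end{equation}

\begin{lem}\label{sing}
\begin{itemize}\item[]
\item[(i)] $\Theta(x_0,t)<2$ for all $x_0$ and all $t>0$.
\item[(ii)] $\mathcal S$ has parabolic Hausdorff dimension at most $n-1$.
\end{itemize}
\end{lem}

\begin{proof}
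If $\Theta(x_0,t)\geq2$, then \eqref{meanvalue} and \eqref{two} force $x_0=0$ and equality in the monotonicity formula. The flow then shrinks self-similarly about $(0,t)$ on the interval $(0,t)$. Since $L_0$ is a cone, the flow is static there, contradicting \eqref{nonstatic}.

For (ii), White's stratification theorem \cite{white97} says that, outside a set of parabolic dimension at most $n-1$, every point has a tangent flow whose negative time slices are of one of two types:
\begin{itemize}
\item an $n$-plane with integer multiplicity;
\item a stationary cone $\R^{n-2}\times N$, with $N$ of dimension two.
\end{itemize}
By (i), the plane has multiplicity one. The link of $N$ is a geodesic network \cite{aa}. Counted with multiplicity, fewer than four arcs meet at each of its points by (i), and their number is even because the flow is cyclic. So the link is a union of great circles, and by (i) there is just one. In both cases the density is one, so the point is regular.
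\end{proof}

By Lemmas \ref{mono} and \ref{sing}, $L_t$ gives no mass to $\mathcal S$. Fix an orientation of $\mathcal R$, so that $\theta:\mathcal R\to\R/2\pi\Z$ is smooth. The next lemma lets us ignore $\mathcal S$ when integrating by parts.

\begin{lem}\label{parts}
Let $\chi\in C_0^\infty(\C^n)$.
\begin{itemize}
\item[(i)] If $G$ is a $C^2$ function of $(\x,\theta,t)$ and $0<t_1<t_2<T$, then
\begin{multline*}
\int_{L_{t_2}}\chi G-\int_{L_{t_1}}\chi G=\int_{t_1}^{t_2}\!\!\int_{L_t}\chi\big((\partial_t-\Delta)G-|H|^2G\big)\,\d t\\
+\int_{t_1}^{t_2}\!\!\int_{L_t}\big(G\langle H,\overline\nabla\chi\rangle-\langle\nabla G,\nabla\chi\rangle\big)\,\d t.
\end{multline*}
\item[(ii)] For almost every $t$ we have $\int_{L_t}\Div(\chi X)=0$ for all smooth tangent vector fields $X$ on the regular part of $L_t$ such that $X$ is bounded and $\Div X$ is integrable on bounded sets. In particular, Stokes' theorem holds on $L_t$.
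\end{itemize}
\end{lem}

\begin{proof}
Cover the relevant compact part of $\mathcal S$ by finitely many parabolic cylinders with radii $\varrho_k$, where $\sum\varrho_k^n<\varepsilon$. Choose $\zeta_k$ with values in $[0,1]$, equal to $0$ on the $k$th cylinder and to $1$ outside its double, with first derivatives of order $\varrho_k^{-1}$ in space and $\varrho_k^{-2}$ in time.

The formula in (i) is classical with $\chi\min_k\zeta_k$ in place of $\chi$, apart from an extra term involving the time derivative of the cut-off. On bounded sets, $|\nabla G|\leq C(1+|H|)$ and $|(\partial_t-\Delta)G|\leq C(1+|H|^2)$. By the mass bound and the Cauchy--Schwarz inequality, the terms involving derivatives of the $\zeta_k$ total at most $C(\varepsilon+\varepsilon^{1/2})$. The other terms converge as $\varepsilon\to0$, which proves (i).

For almost every $t$, the time slice of $\mathcal S$ has zero $(n-1)$-dimensional measure. Part (ii) follows by the same argument, using balls with $\sum\varrho_k^{n-1}<\varepsilon$.
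\end{proof}

\section{Exponential decay}\label{decay}

The following is a version for flows of \cite[Theorem 3.1]{ln}.

\begin{thm}\label{ends}
There are $R_0,C,b>0$ such that, for every $t>0$, the part of $L_t$ outside $B_{R_0\sqrt t}$ is regular and consists of one normal graph over an exterior domain in each of $P_1$ and $P_2$. The graph functions $w$ satisfy
$$t^{-1/2}|w|+|\overline\nabla w|+t^{1/2}|\overline\nabla^2w|\leq Ce^{-b|\x|^2/t}.$$
\end{thm}

\begin{proof}
By transversality, $\max(d_1,d_2)\geq c|\x|$ for some $c>0$. Let $(x_0,t)$ lie in the support, with $d_1(x_0)\leq d_2(x_0)$ say. Taking $f=d_1^2$ in \eqref{meanvalue} gives
\begin{equation}\label{height}
d_1(x_0)^2\leq\int_{P_2}d_1^2\,\Phi(x_0,t)\leq C(t+|x_0|^2)e^{-c^2|x_0|^2/4t}.
\end{equation}

Suppose that $|x_0|/\sqrt t$ is large. By \eqref{meanvalue} and \eqref{two}, all Gaussian ratios in a parabolic neighbourhood of $(x_0,t)$ of size comparable to $\sqrt t$ are at most $1+\varepsilon_0$, with $\varepsilon_0$ as small as we wish. The local regularity theorem, which holds for unit-regular flows \cite{white05,sw}, shows that $(x_0,t)$ is regular. It also bounds the curvature and its derivatives nearby, at scale $\sqrt t$. Interpolating with \eqref{height}, the flow near $(x_0,t)$ consists of graphs over $P_1$ with the stated estimate.

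Hence, for $R$ large, projection onto $P_k$ makes the part of the flow near $P_k$ a finite cover of the connected set $\{(x,t)\in P_k\times(0,T):|x|>R\sqrt t\}$. The cover has one sheet because $L_t\to L_0$.
\end{proof}

The two graphs induce orientations on $P_1$ and $P_2$, independent of $t$. Let $\theta_1,\theta_2$ be the angles of these oriented planes. On the $k$th graph, $|\theta-\theta_k|+\sqrt t\,|H|\leq Ce^{-b|\x|^2/t}$.

Fix a cut-off function $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $B_1$ and supported in $B_2$, and set $\chi_R=\chi(\x/R)$.

\begin{cor}\label{volume}
For every $t>0$,
$$V(t):=\lim_{R\to\infty}\Big(\int_{L_t}\chi_R-\int_{L_0}\chi_R\Big)=-\int_0^t\!\!\int_{L_s}|H|^2\,\d s<0.$$
\end{cor}

\begin{proof}
The limit is finite by Theorem \ref{ends}. Apply Lemma \ref{parts}(i) with $G=1$, and let $t_1\to0$ and then $R\to\infty$, to obtain the equality. If $H$ vanished on $(0,t)$, the same lemma would show that the flow is static there, contrary to \eqref{nonstatic}.
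\end{proof}

\section{The range of the Lagrangian angle}\label{angle}

In this section we show that the planes and the angle are those of a Joyce--Lee--Tsui expander.

\begin{thm}\label{range}
After possibly exchanging the planes and reversing the orientation of $\mathcal R$, the following holds in unitary coordinates with $P_1=\R^n$ and $P_2=\Pi_\phi$. We have $\bar\phi<\pi$, and $\theta$ is a real-valued function with
$$\theta_2=\bar\phi\leq\theta\leq\pi=\theta_1 .$$
\end{thm}

Let $\delta\in[0,\pi]$ be the distance between $\theta_1$ and $\theta_2$ in $\R/2\pi\Z$.

\begin{prop}\label{sturm}
We have $0<\delta<\pi$, and $\theta$ takes its values in the closed arc of length $\delta$ with endpoints $\theta_1$ and $\theta_2$.
\end{prop}

\begin{proof}
Let $A=(a,a+\pi)$ be an open half-circle containing neither $\theta_1$ nor $\theta_2$. Set $g(s)=\max\{\sin(s-a),0\}$. Then $g+g''$ is the sum of Dirac masses at $a$ and $a+\pi$. So the mollifications $g_\varepsilon$ satisfy $g_\varepsilon+g_\varepsilon''\geq0$ and $|g_\varepsilon|,|g_\varepsilon'|\leq1$. Since
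$$(\partial_t-\Delta)g_\varepsilon(\theta)-|H|^2g_\varepsilon(\theta)=-(g_\varepsilon+g_\varepsilon'')(\theta)\,|H|^2\leq0,$$
Lemma \ref{parts}(i) gives, as $\varepsilon\to0$,
$$\int_{L_{t_2}}\chi_Rg(\theta)\leq\int_{L_{t_1}}\chi_Rg(\theta)+2\int_{t_1}^{t_2}\!\!\int_{L_t}|H||\overline\nabla\chi_R|\,\d t.$$
By Theorem \ref{ends}, the last term tends to zero as $R\to\infty$. The same theorem and the mass bound give $\int_{L_t}g(\theta)\leq Ct^{n/2}$, because $g$ is Lipschitz and vanishes at $\theta_1$ and $\theta_2$. Letting $t_1\to0$ we find $g(\theta)\equiv0$, so $\theta$ omits $A$.

If $\delta\in\{0,\pi\}$, such half-circles cover everything except $\theta_1$ and $\theta_2$. Then $H\equiv0$, contradicting Corollary \ref{volume}. Otherwise they cover the complement of the stated arc.
\end{proof}

Label the planes so that the arc is $[\theta_1-\delta,\theta_1]$, and choose unitary coordinates with $P_1=\R^n$ and $P_2=\Pi_\phi$. Reversing the orientation if necessary, we have
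$$\theta_2=\pi-\delta\leq\theta\leq\pi=\theta_1.$$
So far we only know that $\bar\phi\equiv\pi-\delta$ modulo $\pi$.

We recall Nance's half of the angle criterion \cite{nance,lawlor}. Suppose that two oriented $n$-planes can be written, for some orthonormal basis $e_j,f_j$ of $\R^{2n}$, as $\bigwedge_je_j$ and $\bigwedge_j(\cos\beta_j\,e_j+\sin\beta_j\,f_j)$, where
$$0\leq\beta_1\leq\dots\leq\beta_n\leq\pi-\beta_{n-1}.$$
If $\beta_n\leq\beta_1+\dots+\beta_{n-1}$, then some constant $n$-form of comass one calibrates both planes.

\begin{lem}\label{calib}
There are $\alpha_j\in\{\phi_j,\phi_j-\pi\}$ with $\sum_j|\alpha_j|<\pi$ and $\sum_j\alpha_j=\pi-\delta$.
\end{lem}

\begin{proof}
We first show that no constant form $\Upsilon$ of comass one calibrates both $P_1$ and $P_2$. Such a form is $\d\upsilon$ for some $\upsilon$ with linear coefficients. For almost every $t$, Stokes' theorem gives
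\begin{align*}
\int_{L_t}\chi_R-\int_{L_0}\chi_R&\geq\int_{L_t}\chi_R\Upsilon-\int_{L_0}\chi_R\Upsilon\\
&=-\int_{L_t}\d\chi_R\wedge\upsilon+\int_{L_0}\d\chi_R\wedge\upsilon .
\end{align*}
The right-hand side tends to zero as $R\to\infty$ by Theorem \ref{ends}. So $V(t)\geq0$, contradicting Corollary \ref{volume}.

Now choose $\alpha_j\in\{\phi_j,\phi_j-\pi\}$ with $|\alpha_j|\leq\pi/2$, and order the coordinates so that $|\alpha_j|$ is non-decreasing in $j$. If necessary, replace $\alpha_n$ by the other choice to arrange that $\sum\alpha_j\equiv\theta_2$ modulo $2\pi$. Then $P_2=\diag(e^{i\alpha_j})\R^n$ as oriented planes, while $P_1$ is $\R^n$ with its orientation reversed. The angles $\beta_j$ of this oriented pair are
$$|\alpha_1|,\dots,|\alpha_{n-1}|,\ \pi-|\alpha_n|.$$
Nance's condition must fail, which says that $\sum|\alpha_j|<\pi$. Finally, $\sum\alpha_j$ and $\pi-\delta$ both lie in $(-\pi,\pi)$ and are congruent modulo $2\pi$, so they are equal.
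\end{proof}

\begin{lem}\label{mixed}
None of the $\alpha_j$ is negative.
\end{lem}

\begin{proof}
Suppose that $\alpha_j<0$. By Lemma \ref{calib},
$$\delta=\pi-\sum_k\alpha_k>\sum_k(|\alpha_k|-\alpha_k)\geq2|\alpha_j|,$$
so $\sigma=|\alpha_j|/\delta$ lies in $(0,1/2)$. Set $\psi=\sigma(\theta-\pi)$, and define real functions $\rho,\eta$ and real tangent vector fields $A,B$ by
$$e^{-i\psi}z_j=\rho+i\eta,\qquad e^{-i\psi}\nabla z_j=A+iB.$$
The Lagrangian condition gives $|A|^2+|B|^2=1$. Since $\psi=0$ when $\theta=\theta_1$ and $\psi=\alpha_j$ when $\theta=\theta_2$, both $\eta$ and $B$ vanish on $P_1$ and $P_2$. By Theorem \ref{ends} they decay exponentially, and $\int_{L_t}\eta^2\leq Ct^{1+n/2}$.

Put $Z=\langle\rho B+\eta A,\nabla\theta\rangle$. As functions of $(\x,\theta)$ we have $\rho_\theta=\sigma\eta$ and $\eta_\theta=-\sigma\rho$. Thus \eqref{chain} gives
\begin{equation}\label{eta}
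\begin{split}
(\partial_t-\Delta)\eta^2-|H|^2\eta^2&=4\sigma Z-2|B|^2-\big(2\sigma^2\rho^2+(1-2\sigma^2)\eta^2\big)|H|^2\\
&\leq4\sigma Z.
\end{split}
\end{equation}

To control $Z$, consider $X=\re(e^{-2i\psi}z_j\nabla z_j)=\rho A-\eta B$. From $H=J\nabla\theta$ we get $\Delta z_j=i\langle\nabla z_j,\nabla\theta\rangle$, and therefore
$$\Div X=|A|^2-|B|^2-(1-2\sigma)Z=1-2|B|^2-(1-2\sigma)Z.$$
On each plane of $L_0$ the corresponding vector field has divergence $1$. Integrate $\Div(\chi_RX)$ over $L_t$ and over $L_0$, and subtract. The terms containing $\overline\nabla\chi_R$ cancel as $R\to\infty$, by Theorem \ref{ends}. For almost every $t$ we obtain
$$(1-2\sigma)\int_{L_t}Z=V(t)-2\int_{L_t}|B|^2\leq V(t).$$
Now apply Lemma \ref{parts}(i) to $\eta^2$, use \eqref{eta}, and let $R\to\infty$ and $t_1\to0$. The result is
$$0\leq\int_{L_t}\eta^2\leq\frac{4\sigma}{1-2\sigma}\int_0^tV(s)\,\d s<0,$$
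a contradiction.
\end{proof}

Hence $\alpha_j=\phi_j$ for all $j$, and $\bar\phi=\pi-\delta$. This proves Theorem \ref{range}.

\section{A subsolution of the heat equation}\label{sub}

For a real symmetric matrix $M$ with eigenvalues $\cot\beta_j$, where $\beta_j\in(0,\pi)$, set $\vartheta(M)=\sum_j\beta_j$. This is a continuous choice of argument for $\det(M+i)$. Define a quadratic form on $\C^n$ and a function of two angles by
$$q_M(x+iy)=\langle x,y\rangle-\langle y,My\rangle,\qquad F(\alpha,\beta)=\frac{\sin\alpha\,\sin(\beta-\alpha)}{\sin\beta}.$$
Note that $F$ has period $\pi$ in $\alpha$.

The next inequality is contained in \cite[Section 3.1]{lw}, where it is related to Y.~Yuan's convexity theorem \cite{yyuan}. We include a short proof along the same lines.

\begin{lem}\label{trace}
If $\vartheta(M)<\pi$ and $E$ is a Lagrangian plane with angle $\theta$ modulo $\pi$, then $\tr_Eq_M\leq F(\theta,\vartheta(M))$.
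\end{lem}

\begin{proof}
There is an orthonormal basis $e_j$ of $\R^n$ such that $E$ is spanned by vectors $e^{i\alpha_j}e_j$, with $\sum\alpha_j\equiv\theta$ modulo $\pi$. Then
$$\tr_Eq_M=\sum_j(\sin\alpha_j\cos\alpha_j-M_{jj}\sin^2\alpha_j).$$
The diagonal of $M$ is a convex combination of permutations of its eigenvalues. So we may assume that $M_{jj}=\cot\beta_j$, and then $\tr_Eq_M=\sum_jF(\alpha_j,\beta_j)$. By induction it suffices to show that
\begin{equation}\label{superadd}
F(\alpha_1,\beta_1)+F(\alpha_2,\beta_2)\leq F(\alpha_1+\alpha_2,\beta_1+\beta_2)
\end{equation}
whenever $\beta_1,\beta_2>0$ and $\beta_1+\beta_2<\pi$.

Put $\alpha_3=\pi-\alpha_1-\alpha_2$ and $\beta_3=\pi-\beta_1-\beta_2$, and let $s_k=\sin\beta_k$ and $\nu_k=2\alpha_k-\beta_k$. The right-hand side of \eqref{superadd} is $-F(\alpha_3,\beta_3)$. Since $\sum\nu_k=\pi$,
$$|s_1-s_2e^{i\nu_3}-s_3e^{-i\nu_2}|^2=\sum_ks_k^2-2s_1s_2s_3\sum_k\frac{\cos\nu_k}{s_k}.$$
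This is non-negative, and it vanishes when every $\nu_k$ is replaced by $\beta_k$. Hence
$$2\sum_{k=1}^3F(\alpha_k,\beta_k)=\sum_{k=1}^3\frac{\cos\nu_k-\cos\beta_k}{s_k}\leq0,$$
which is \eqref{superadd}.
\end{proof}

Let $\Sigma$ be the Joyce--Lee--Tsui expander with angles $\phi_j$, and let $r_j,\psi_j,\gamma$ be its functions in \eqref{ode}. For $\tau\in(\bar\phi,\pi)$ define
\begin{equation}\label{D}
D(\x,\tau)=\sum_{j=1}^n\frac{\sin\phi_j}{\sin\psi_j(\tau)\,\sin(\phi_j-\psi_j(\tau))}\,\big(\im(e^{-i\psi_j(\tau)}z_j)\big)^2\geq0 .
\end{equation}

\begin{prop}\label{subsol}
Let $\tau$ be a solution of the heat equation, with values in $(\bar\phi,\pi)$, along a smooth Lagrangian mean curvature flow with angle $\theta$. Then
$$(\partial_t-\Delta)D(\x,\tau)\leq2F(\theta,\tau)+2F(\theta^*,\tau^*),$$
where $s^*=\bar\phi+\pi-s$. In particular, the right-hand side vanishes if $\tau=\theta$.
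\end{prop}

\begin{proof}
Set $c_j=\cot\psi_j$, $M(\tau)=\diag(c_j(\tau))$ and $h(\x,\tau)=q_{M(\tau)}(\x)$. We claim that
\begin{equation}\label{Qh}
Q[h]\leq2F(\theta,\tau)
\end{equation}
for every point $\x=x+iy$, every Lagrangian plane $E$ with angle $\theta$ in the role of $TL$, and every vector in $E$ in the role of $\nabla\tau$. By continuity we may assume that $y\neq0$.

From \eqref{ode} we have $\psi_j''=-2\cot\gamma\,(\psi_j')^2$. Writing $m_j=(\psi_j'/\sin\psi_j)^2>0$, this gives
\begin{equation}\label{cj}
\frac{c_j''}2=m_j(\cot\gamma+\cot\psi_j),\qquad\frac{c_j''}2-\frac{(c_j')^2}{c_j+i}=m_j(\cot\gamma+i).
\end{equation}
Since $\gamma+\psi_j\leq\tau<\pi$, the first identity shows that $k=\frac12\langle y,M''y\rangle$ is positive.

Let $w=M'y\neq0$, and let $W$ be the projection of $iw$ onto $E$. Completing the square,
\begin{align*}
Q[h]&=2\tr_Eq_M-4\langle W,\nabla\tau\rangle-2k|\nabla\tau|^2\\
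&\leq2\tr_Eq_M+\frac{2|W|^2}k=2\tr_Eq_{\hat M},
\end{align*}
where $\hat M=M-k^{-1}ww^T$. For $0<\nu\leq k^{-1}$ we have
$$\det(M-\nu ww^T+i)=\det(M+i)\Big(1-\nu\sum_j\frac{w_j^2}{c_j+i}\Big),$$
and the last factor lies in the upper half-plane. At $\nu=k^{-1}$ it equals $k^{-1}(\cot\gamma+i)\sum_jm_jy_j^2$, by \eqref{cj}. Following the argument continuously from $\nu=0$, we find
$$\vartheta(\hat M)=\sum_j\psi_j+\gamma=\tau<\pi.$$
Now \eqref{Qh} follows from Lemma \ref{trace}.

The isometry $I(z)=(e^{i\phi_1}\bar z_1,\dots,e^{i\phi_n}\bar z_n)$ takes Lagrangian planes with angle $\theta$ to Lagrangian planes with angle $\theta^*$ modulo $\pi$. So $h^*(\x,\tau)=h(I\x,\tau^*)$ satisfies $Q[h^*]\leq2F(\theta^*,\tau^*)$. Writing $e^{-i\psi_j(\tau)}z_j=\rho_j+i\eta_j$ and using \eqref{sym}, we have
$$h=-\sum_j\big(\rho_j\eta_j+\eta_j^2\cot\psi_j\big),\qquad h^*=\sum_j\big(\rho_j\eta_j-\eta_j^2\cot(\phi_j-\psi_j)\big).$$
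Therefore $D=-(h+h^*)$, and \eqref{chain} gives $(\partial_t-\Delta)D=Q[h]+Q[h^*]$.
\end{proof}

\section{Uniqueness Theorem for flows}\label{flows}

We return to the flow in Theorem B, normalized as in Theorem \ref{range}.

\begin{prop}\label{vanish}
At every regular point with $\bar\phi<\theta<\pi$, we have $z_j\in e^{i\psi_j(\theta)}\R$ for all $j$.
\end{prop}

\begin{proof}
The coefficients of $D$ blow up at the ends of the interval, so we compress $\theta$ slightly. Let $\theta_0=(\bar\phi+\pi)/2$ and, for $\varepsilon\in(0,1)$, set
$$\tau=\theta+\varepsilon(\theta_0-\theta).$$
This solves the heat equation and stays in a compact subinterval of $(\bar\phi,\pi)$.

If $\theta\geq\theta_0$, then $\tau\leq\theta\leq\pi$ and $F(\theta,\tau)\leq0$. If $\theta<\theta_0$, then $\tau\in[\bar\phi,\theta_0]$ and $F(\theta,\tau)\leq C\varepsilon$. The same applies to $(\theta^*,\tau^*)$. By Proposition \ref{subsol},
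$$(\partial_t-\Delta)D(\x,\tau)\leq C_1\varepsilon\quad\text{on }\mathcal R,$$
with $C_1$ independent of $\varepsilon$.

If $\x\in P_1$ and $\theta=\pi$, then $\tau=\pi-\varepsilon\delta/2$ and
$$D(\x,\tau)=\sum_j\frac{\sin\phi_j\,\sin\psi_j(\tau)}{\sin(\phi_j-\psi_j(\tau))}\,x_j^2.$$
These coefficients tend to zero as $\varepsilon\to0$. By \eqref{sym} the same is true on $P_2$ with $\theta=\bar\phi$. Now $D$ is homogeneous of degree two in $\x$. So by Theorem \ref{ends} there are $\kappa_\varepsilon>0$, tending to zero with $\varepsilon$, and $R_\varepsilon$ such that $D(\x,\tau)\leq\kappa_\varepsilon|\x|^2$ on $L_t\setminus B_{R_\varepsilon\sqrt t}$.

Since $|\x|^2+2nt$ solves the heat equation, the function
$$G=D(\x,\tau)-\kappa_\varepsilon(|\x|^2+2nt)-C_1\varepsilon t$$
is a subsolution, and so is $G_+^3$. On $L_t$, the function $G_+$ vanishes outside $B_{R_\varepsilon\sqrt t}$ and is at most $C_\varepsilon t$ inside. By Lemma \ref{parts}(i), $\int_{L_t}G_+^3$ is non-increasing in $t$, and it tends to zero as $t\to0$. Hence $G\leq0$ on $\mathcal R$.

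Letting $\varepsilon\to0$ gives $D(\x,\theta)=0$ wherever $\bar\phi<\theta<\pi$.
\end{proof}

Let $\mathcal O$ be the open subset of $\mathcal R$ where $H\neq0$. By Corollary \ref{volume}, it contains points with $t$ arbitrarily small.

\begin{lem}\label{local}
Each component of $\mathcal O$ is an open subset of the space-time track of $\sqrt{2(t-t')}\,\Sigma$, for some $t'\in\R$.
\end{lem}

\begin{proof}
On $\mathcal O$ we have $\nabla\theta\neq0$, so $\bar\phi<\theta<\pi$. By Proposition \ref{vanish}, $z_j=\xi_jr_j(\theta)e^{i\psi_j(\theta)}$ for a smooth map $\xi:\mathcal O\to\R^n$. On a time slice, \eqref{ode} gives
$$e^{-i\psi_j}\d z_j=r_j\,\d\xi_j-(\cot\gamma+i)v_j\,\d\theta,\qquad\text{where }v_j=\xi_j/r_j.$$

Fix a point where $\xi\neq0$, and let $E$ be the image of the tangent plane under $\diag(e^{-i\psi_j})$. This is a Lagrangian plane with angle $\theta-\sum\psi_j=\gamma$. Choose a tangent vector $e$ with $\d\theta(e)=1$.

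The image of $\ker\d\theta$ is an $(n-1)$-dimensional subspace of $\R^n$, and the image of $e$ has imaginary part $-v$. As $E$ is Lagrangian, this subspace is $v^\bot$. In other words, $\sum\xi_j\d\xi_j$ vanishes on $\ker\d\theta$. Moreover
$$E=v^\bot\oplus\R\,(\cot\gamma-\mu+i)v,\qquad\text{where }\mu=|v|^{-2}\sum_j\xi_j\,\d\xi_j(e).$$
This plane has angle $\gamma$ modulo $\pi$ only if $\mu=0$. Thus $\nabla|\xi|^2=0$, and this is also true where $\xi=0$.

So $c=|\xi|$ is locally a function of $t$ alone. It is positive, since $\xi=0$ only at the origin. Locally the flow therefore agrees with $c(t)\Sigma$. This family has normal velocity $(\dot c/c)\x^\bot$ and mean curvature $c^{-2}\x^\bot\neq0$. Hence $c^2-2t$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\mathcal O'$ be a component of $\mathcal O$, and let $\mathcal M$ be the track of $\sqrt{2(t-t')}\,\Sigma$ over $\max\{t',0\}<t<T$ which contains it.

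A limit point of $\mathcal O'$ in $\mathcal M\setminus\mathcal S$ is regular. It has $H\neq0$ by continuity, because the mean curvature of $\Sigma$ vanishes nowhere. So $\mathcal O'$ is open and closed in $\mathcal M\setminus\mathcal S$. Now $\mathcal M$ is a connected $(n+1)$-manifold, and $\mathcal S$ is closed with Hausdorff dimension at most $n-1$. Hence $\mathcal M\setminus\mathcal S$ is connected and equals $\mathcal O'$.

In particular, the two graphs in Theorem \ref{ends} are the ends of $\sqrt{2(t-t')}\,\Sigma$ for $t>\max\{t',0\}$. They determine $t'$ through the equation $2(t-t')H=\x^\bot$. So $t'$ is the same for every component, and $\mathcal O=\mathcal M\setminus\mathcal S$. Since $\mathcal O$ contains points with arbitrarily small $t$, we have $t'\leq0$. Since $L_t\to L_0$, we cannot have $t'<0$. Thus $t'=0$.

Finally, $\mathcal R\setminus\mathcal O$ is open and closed in $\mathcal R$, has $H=0$, and has bounded time slices. Apply Lemma \ref{parts}(ii) to the vector field equal to $\x^\top$ on this set and to zero on $\mathcal O$. Its divergence on the set is $n$, so almost every slice has zero mass, and the set is empty. Therefore $L_t=\sqrt{2t}\,\Sigma$ for all $t>0$. Undoing the translation of time in \eqref{nonstatic} proves the theorem.
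\end{proof}

\section{Uniqueness Theorem for self-expanders}\label{expanders}

Let $L$ be as in Theorem A. The mass measures of $\sqrt{2t}L$ form an integral Brakke flow $(L_t)$ tending to $L_0=P_1+P_2$. It is cyclic because $\partial L=0$.

The flow is also unit-regular. Indeed, $H$ is locally bounded, so the density of the varifold $L_t$ is at least one at each point of its support. By the monotonicity formula, it is at most the Gaussian density there. If the latter equals one, Allard's theorem \cite{allard} and elliptic regularity show that $L_t$ is smooth near the point, and self-similarity then gives a smooth flow nearby.

The regular part is Lagrangian, and the current $L$ orients it continuously by the constancy theorem.

\subsection*{Transverse case}
Suppose that $K=\{0\}$. If $n\geq2$ we apply Theorem B. By self-similarity either the flow is static or $t_*=0$, which is the claim.

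Let $n=1$ and $L\neq L_0$. The proof of Lemma \ref{sing}(i) still shows that all densities are below two. A tangent cone of $L$ consists of an even number of rays, so it is a line, and $L$ is a union of smooth properly embedded curves.

Consider a point of one of these curves that is closest to the origin. By uniqueness for the ordinary differential equation $H=\x^\bot$, the curve is either a line through the origin or a rotation of one branch of the curve $\Sigma$ of Section \ref{basic}, with $a_1^{-1/2}$ equal to its distance from the origin. Such a branch is asymptotic to two rays making the angle
$$\phi_1=\int_{\R}\frac{|s|\,\d s}{(1+s^2)\sqrt{(1+s^2)e^{s^2/a_1}-1}},$$
which increases strictly from $0$ to $\pi$ as $a_1$ goes from $0$ to $\infty$. There are four asymptotic rays in all. Since $L\neq L_0$, it consists of two such branches, lying in opposite sectors and with the same $a_1$. So $L$ is a Joyce--Lee--Tsui expander.

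\subsection*{General case}
For $e\in K$, the function $f=\langle\x,Je\rangle^2$ vanishes on $P_1\cup P_2$. By \eqref{meanvalue} it vanishes on the support of $L$. So almost every tangent plane of $L$ is orthogonal to $JK$ and, being Lagrangian, contains $K$.

As $\partial L=0$, the homotopy formula shows that $L$ is invariant under translations along $K$. Hence $L=K\times L'$ for a locally integral cycle $L'$ in $(K\oplus JK)^\bot$; see \cite[4.3.15]{federer}. This $L'$ is a Lagrangian self-expander asymptotic to the transverse planes $P_1\cap K^\bot$ and $P_2\cap K^\bot$. The transverse case applied to $L'$ completes the proof of Theorem A.\hfill$\square$

\end{document}
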